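\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cont}{{\operatorname{cont}}}
\newcommand{\et}{{\operatorname{\acute{e}t}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
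\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\newtheorem{rks}[thm]{Remarks}
\newtheorem{qn}[thm]{Question}

\begin{document}
\title[Galois symbols]{The Galois symbol of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Somekawa conjectured that the Galois symbol attached to $r$ semi-abelian varieties and an integer $n$ is injective. We show that this fails for abelian varieties over every global field and every nonarchimedean local field, for all $r\ge 2$ and all $n\ge 2$ prime to the characteristic. Over $\Q$, it already fails for two copies of an elliptic curve.
\end{abstract}
\maketitle

\tableofcontents

\subsection*{Introduction}

Let $G_1,\dots,G_r$ be semi-abelian varieties over a field $k$, and let $n$ be invertible in $k$. Following an idea of Kato, Somekawa \cite{som} defined a group $K(k;G_1,\dots,G_r)$ and a \emph{Galois symbol}
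\begin{equation}\label{eq0}
s_n:K(k;G_1,\dots,G_r)/n\to H^r(k,G_1[n]\otimes\dots\otimes G_r[n]),
\end{equation}
which he conjectured to be injective. If all the $G_i$ are equal to $\mathbf{G}_m$, this is the norm residue map of Milnor $K$-theory. Spie\ss\ and Yamazaki \cite{sy} found a counterexample in which the $G_i$ are nonsplit tori. The case that matters for zero-cycles is that of abelian varieties over local and global fields. There, injectivity has been proved under various hypotheses (Remarks \ref{r1}), and to my knowledge the conjecture has remained open.

This paper disproves it in that case. If $k$ is any field with a discrete valuation and $n\ge 2$, there is an abelian variety $A$ over $k$ such that \eqref{eq0}, with all $G_i$ equal to $A$, has a nonzero kernel for every $r\ge 2$ (Corollary \ref{c1}). For $k=\Q$ or $\Q_3$ and $n=2$, one may take the elliptic curve
\[A:\ y^2=x(x+2)(x+18).\]
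The kernel then contains $\{a,\dots,a\}\neq 0$, where $a=(0,0)$ (Corollary \ref{c2}). Over a local field, and for $r\geq 3$, we compute the kernel exactly for the basic examples (Proposition \ref{p3}).

The proof imitates the real case, where a zero-cycle has a degree modulo $2$ on each connected component of the real locus. We define ``signs'' over a nonarchimedean field and prove a reciprocity law for them (Proposition \ref{p1}). Signs can be multiplied indefinitely, whatever the cohomological dimension of the field, and twists of the Tate curve carry nontrivial ones. The same tool gives K3 surfaces over $p$-adic fields whose cycle class map with finite coefficients is not injective (Theorem \ref{t2}).

All the examples have bad reduction, and the case of good reduction is not addressed here.

\section{Basic properties of Somekawa's groups}

\subsection{Generators and relations} Throughout, a \emph{curve} over a field $k$ is a normal integral projective $k$-scheme of dimension $1$. It need not be geometrically connected.

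Let $A$ be an abelian variety over $k$. We write $K_r(k;A)$ for $K(k;A,\dots,A)$, with $r$ copies of $A$. By \cite[\S 1]{som}, this group is generated by symbols $\{a_1,\dots,a_r\}_{L/k}$, where $L/k$ is finite and $a_i\in A(L)$. The symbols are additive in each $a_i$ and are subject to two further relations.

\begin{itemize}
\item[(R1)] For a $k$-embedding $L_1\subseteq L_2$, a point $a_i\in A(L_2)$ and points $a_j\in A(L_1)$ for $j\ne i$,
\[\{a_1,\dots,a_i,\dots,a_r\}_{L_2/k}=\{a_1,\dots,\Tr_{L_2/L_1}a_i,\dots,a_r\}_{L_1/k}.\]
\item[(R2)] For a curve $C$ over $k$, morphisms $f_1,\dots,f_r:C\to A$ and $\phi\in k(C)^*$,
\[\sum_{y}\ord_y(\phi)\,\{f_1(y),\dots,f_r(y)\}_{k(y)/k}=0,\]
where $y$ runs through the closed points of $C$.
\end{itemize}

We drop the subscript when $L=k$. The group $K_r(k;A)$ is covariant in $A$. We shall use two more constructions from \cite[\S 1]{som}.

First, any field extension $F/k$ gives a restriction map $K_r(k;A)\to K_r(F;A_F)$. If $L/k$ is separable and $L\otimes_kF=\prod M_i$, it sends $\{a_1,\dots,a_r\}_{L/k}$ to $\sum_i\{a_1,\dots,a_r\}_{M_i/F}$.

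Second, for $n$ invertible in $k$, the Galois symbol \eqref{eq0} is given by
\[s_n(\{a_1,\dots,a_r\}_{L/k})=\Cor_{L/k}\big(\delta(a_1)\cup\dots\cup\delta(a_r)\big),\]
where $\delta:A(L)\to H^1(L,A[n])$ is the Kummer map.

\subsection{Change of base field} The next lemma allows us to enlarge $k$.

\begin{lemma}\label{l1} Let $k_1/k$ be a finite separable extension, $A$ an abelian variety over $k_1$, and $a\in A(k_1)$. Suppose that $\{a,\dots,a\}$ is a nonzero element of the kernel of $s_n$ on $K_r(k_1;A)/n$. Then $s_n$ is not injective on $K_r(k;B)/n$, where $B=R_{k_1/k}A$ is the Weil restriction.
\end{lemma}

\begin{proof} The diagonal factor of $k_1\otimes_kk_1$ makes $A$ a direct factor of $B_{k_1}$. Let $i:A\to B_{k_1}$ and $\pi:B_{k_1}\to A$ be the inclusion and the projection, and put
\[\xi=\{i(a),\dots,i(a)\}_{k_1/k}\in K_r(k;B).\]
Then $s_n(\xi)=\Cor_{k_1/k}\,i_*s_n(\{a,\dots,a\})=0$.

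Now restrict $\xi$ to $k_1$ and apply $\pi_*$. The result is $\sum_M\{a_M,\dots,a_M\}_{M/k_1}$, where $M$ runs through the factors of $k_1\otimes_kk_1$, and the $a_M$ are the components of $i(a)\in B(k_1)=A(k_1\otimes_kk_1)$. These components are $a$ on the diagonal factor and $0$ on the others. So the sum is $\{a,\dots,a\}$, and $\xi$ is not divisible by $n$.
\end{proof}

\section{Signs}\label{s2}

In this section and the next, $K$ is a field which is complete for a nontrivial nonarchimedean absolute value, and $l$ is a prime invertible in $K$. We assume that $\mu_l\subset K$, and we fix $c\in K^*$ which is not an $l$-th power. Put
\[K'=K(c^{1/l}),\qquad G=\Gal(K'/K).\]

\subsection{Test fields}

\begin{defn} A \emph{test field} is an extension $L$ of $K$, complete for an absolute value extending that of $K$, in which $c$ is not an $l$-th power.
\end{defn}

A finite extension of $K$ which is not a test field contains a copy of $K'$, so its degree is divisible by $l$.

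\begin{lemma}\label{l2} If $L$ is a test field and $\alpha,\beta\in L$, then
\[|\alpha^l-c\beta^l|\ge |l|^2\max(|\alpha^l|,|c\beta^l|).\]
\end{lemma}

\begin{proof} Otherwise $|\alpha^l|=|c\beta^l|\ne 0$, and $u=c\beta^l/\alpha^l$ satisfies $|1-u|<|l|^2$. By Hensel's lemma, $u$ is an $l$-th power in $L$. Hence so is $c$, a contradiction.
\end{proof}

\subsection{Definition and products} We put $|\infty|=+\infty$ on $\P^1$.

\begin{defn}\label{d1} Let $X$ be a proper $K$-scheme. A \emph{sign} on $X$ is a family of maps $e:X(L)\to\{0,1\}$, indexed by the test fields and compatible with isometric $K$-embeddings, with the following property. For every curve $C$ over $K$ and every morphism $f:C\to X$, there are a morphism $g:C\to\P^1_K$ and a real number $0<\rho<1$ such that
\begin{equation}\label{eq1}
\begin{aligned}
e(f(y))=1&\ \Longrightarrow\ |g(y)|\le\rho,\\
e(f(y))=0&\ \Longrightarrow\ |g(y)|\ge\rho^{-1}
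\end{aligned}
\end{equation}
for all test fields $L$ and all $y\in C(L)$.
\end{defn}

\begin{lemma}\label{l3} a) The pull-back of a sign by a morphism is a sign.\\
b) If $e$ is a sign, so is $1-e$.\\
c) If $e_1,e_2$ are signs on $X$, so is $e_1e_2$.
\end{lemma}

\begin{proof} Part a) is clear. For b), replace $g$ by $1/g$.

For c), let $f:C\to X$ be given. Choose $g_1,g_2$ as in \eqref{eq1}, with the same $\rho$. If one of them is the constant $\infty$, take $g=\infty$. Otherwise put
\[g=g_1^{lN}-c\,g_2^{lN}\in K(C)\]
for an integer $N\ge1$. Let $y\in C(L)$, with $L$ a test field, and put $\mu=\max(|g_1(y)|,|g_2(y)|)$. Then $\mu\le\rho$ if $e_1e_2(f(y))=1$, and $\mu\ge\rho^{-1}$ otherwise.

If $y$ is a pole of $g_1$ or $g_2$, it is a pole of $g$. Indeed, a cancellation of the leading terms would make $c$ an $l$-th power in the residue field of the underlying closed point, hence in $L$. If $y$ is not a pole of either, Lemma \ref{l2} gives
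\[|l|^2\min(1,|c|)\,\mu^{lN}\le|g(y)|\le\max(1,|c|)\,\mu^{lN}.\]
So $g$ satisfies \eqref{eq1} for $e_1e_2$ as soon as $N$ is large enough, independently of $L$ and $y$.
\end{proof}

\subsection{Reciprocity} For a sign $e$ on $X$, define a homomorphism $\deg_e:Z_0(X)\to\Z/l$ on closed points by
\[\deg_e(x)=\begin{cases}[K(x):K]\,e(x)&\text{if $K(x)$ is a test field,}\\ 0&\text{otherwise.}\end{cases}\]
Only points of degree prime to $l$ contribute. It follows that $\deg_e\circ f_*=\deg_{e\circ f}$ for any morphism $f$ of proper $K$-schemes.

\begin{prop}\label{p1} The map $\deg_e$ factors through $CH_0(X)$.
\end{prop}

\begin{proof} By the last remark, we may assume that $X=C$ is a curve. We must show that $\deg_e(\Div\phi)=0$ for $\phi\in K(C)^*$. Choose $g$ as in \eqref{eq1}. If $g$ is constant, then $\deg_e$ is either $0$ or the degree modulo $l$, and we are done. So assume that $g$ is finite.

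Let $T$ be the coordinate of $\P^1$. For $\psi\in\bar K(T)^*$, let $\nu(\psi)$ be the number of zeros minus the number of poles of $\psi$ in the disc $|T|<1$ of $\bar K$, counted with multiplicities. Put $\psi=N_{K(C)/K(T)}(\phi)$, so that $\Div\psi=g_*\Div\phi$. The closed points whose residue field is not a test field have degree divisible by $l$. Hence
\begin{equation}\label{eq2}
\deg_e(\Div\phi)\equiv\sum_{|g(y)|<1}\ord_y(\phi)\,[K(y):K]=\nu(\psi)\pmod l.
\end{equation}

Let $F$ and $F'$ be the completions of $K(T)$ and $K'(T)$ for the Gauss norm $\|\cdot\|$. Thus $F'=F\otimes_KK'$. Consider the finite $F$-algebra
\[\Lambda=K(C)\otimes_{K(T)}F.\]
Each residue field $L$ of $\Lambda$ is a complete valued extension of $K$. It comes with a point $y\in C(L)$ such that $|g(y)|=\|T\|=1$. By \eqref{eq1}, $L$ cannot be a test field. So $c$ is an $l$-th power in every residue field of $\Lambda$, hence in $\Lambda$ itself, since $l$ is invertible.

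Therefore $\Lambda$ has a structure of $F'$-algebra. By transitivity of norms, $\psi=N_{\Lambda/F}(\phi)$ is a norm from $F'$. Since $K'(T)$ is dense in $F'$, we may write
\[\psi=N_{K'(T)/K(T)}(\psi_1)\cdot\psi_2,\qquad \psi_1\in K'(T)^*,\quad\|\psi_2-1\|<1.\]

The automorphisms of $\bar K/K$ are isometries, so $\nu$ takes the value $l\,\nu(\psi_1)$ on the first factor. For a polynomial, the Newton polygon shows that $\nu$ is the least index at which the coefficients reach their maximal absolute value. If $\psi_2=P/Q$ with polynomials $P,Q$, then $\|P-Q\|<\|Q\|$, so this index is the same for $P$ and $Q$. Thus $\nu(\psi_2)=0$, and \eqref{eq2} concludes the proof.
\end{proof}

\section{Twists of the Tate curve}\label{s3}

\subsection{The trace zero variety}\label{s3.1} Let $E$ be an elliptic curve over a field $k$, and let $k'/k$ be a cyclic extension of degree $l$ with group $G$. Put
\[A=\Ker(\Tr:R_{k'/k}E_{k'}\to E).\]
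For an extension $L/k$, the group $A(L)$ consists of the points $P\in E(L\otimes_kk')$ such that $\sum_{\sigma\in G}\sigma P=0$. In particular, it contains $E(L)[l]$.

If $\Omega$ is a field containing $k'$, the maps $\omega\otimes\lambda\mapsto\omega\,\sigma(\lambda)$ give an identification
\begin{equation}\label{eq3}
A(\Omega)=\Big\{(P_\sigma)\in\prod_{\sigma\in G}E(\Omega)\ \Big|\ \sum_\sigma P_\sigma=0\Big\}.
\end{equation}
A $k$-automorphism $\gamma$ of $\Omega$, with image $\bar\gamma\in G$, acts by
\begin{equation}\label{eq4}
(\gamma P)_{\bar\gamma\sigma}=\gamma(P_\sigma).
\end{equation}

Thus $A$ is an abelian variety, and $A_{k'}\simeq E_{k'}^{l-1}$. For $l=2$, it is the quadratic twist of $E$ by $k'$.

\subsection{A homomorphism to $\Z/l$}\label{s3.2} Now take for $k'/k$ the extension $K'/K$ of \S\ref{s2}. Take for $E$ the Tate curve with parameter $q\in K$, where $0<|q|<1$. By \cite{tate}, there are functorial isomorphisms $L^*/q^\Z\simeq E(L)$ for all complete valued extensions $L$ of $K$. The $x$-coordinate of the image of $u\in L^*\setminus q^\Z$ is
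\begin{equation}\label{eq5}
x(u)=\sum_{i\in\Z}\frac{q^iu}{(1-q^iu)^2}-2\sum_{i\ge1}\frac{iq^i}{1-q^i}.
\end{equation}
Define a homomorphism
\[t:E(L)\to\R/\Z,\qquad t(u)=\frac{\log|u|}{\log|q|}.\]
It is compatible with isometric $K$-embeddings.

Let $L$ be a test field. Then $L'=L\otimes_KK'$ is a complete valued field on which $G$ acts by isometries. For $P\in A(L)\subset E(L')$, we get
\[l\,t(P)=t\Big(\sum_\sigma\sigma P\Big)=0.\]
We may therefore write $t(P)=\epsilon(P)/l$, which defines a homomorphism
\[\epsilon:A(L)\to\Z/l.\]

For the rest of this section, we suppose given $a\in A(K)$ such that $\epsilon(a)=1$.

\begin{lemma}\label{l4} For $j\in\Z/l$, the characteristic function $e_j$ of the condition $\epsilon=j$ is a sign on $A$.
\end{lemma}

\begin{proof} The function $e_j$ is the pull-back of $e_0$ under translation by a multiple of $a$. By Lemma \ref{l3}, it suffices to treat $1-e_0$.

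Let $L$ be a test field and $P\in A(L)$. If $\epsilon(P)=0$, then $P$ is represented by some $u\in L'$ with $|u|=1$, and \eqref{eq5} gives
\[|x(P)|=|1-u|^{-2}\ge1,\]
with $x(P)=\infty$ if $P=0$. If $\epsilon(P)\ne0$, we may choose $u$ such that $|u|$ and $|q/u|$ are at most $|q|^{1/l}$. Then \eqref{eq5} gives
\[|x(P)|\le|q|^{1/l}.\]

Let $f:C\to A$ be a morphism from a curve. If $c$ is an $l$-th power in $K(C)$, then $C$ is a $K'$-scheme. It has no points in test fields, and there is nothing to prove. Otherwise $C_{K'}$ is a curve, and $f$ corresponds to a morphism $f':C_{K'}\to E$. If $f'=0$, take $g=\infty$. If not, put
\[g=q^{-1}N_{K'(C)/K(C)}(x\circ f')^2\in K(C).\]

Let $y\in C(L)$, with $L$ a test field. The values at $y$ of the $l$ conjugates of $x\circ f'$ are the conjugates of $x(f(y))\in\P^1(L')$. They are all finite or all infinite, so
\[|g(y)|=|q|^{-1}|x(f(y))|^{2l}.\]
By the two estimates above, \eqref{eq1} holds for $1-e_0$ with $\rho=|q|$.
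\end{proof}

\begin{prop}\label{p2} For every $r\ge1$, there is a homomorphism $\theta:K_r(K;A)\to\Z/l$ such that
\[\theta(\{a_1,\dots,a_r\}_{L/K})=[L:K]\,\epsilon(a_1)\cdots\epsilon(a_r)\]
if $L$ is a test field, and which vanishes on the other symbols. In particular, $\theta(\{a,\dots,a\})=1$.
\end{prop}

\begin{proof} The formula is additive in each $a_i$.

We check (R1). If $l$ divides $[L_1:K]$, both sides have image $0$. Otherwise $L_1$ is a test field, and it suffices to prove that for $P\in A(L_2)$,
\begin{equation}\label{eq6}
\epsilon(\Tr_{L_2/L_1}P)=\begin{cases}[L_2:L_1]\,\epsilon(P)&\text{if $L_2$ is a test field,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Use \eqref{eq3} with $\Omega=\bar K$. We have $\Tr_{L_2/L_1}P=\sum_\gamma\gamma P$. Here $\gamma$ runs through chosen extensions to $\bar K$ of the $L_1$-embeddings of $L_2$, each counted with multiplicity equal to the inseparable degree. By \eqref{eq4},
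\[t\big((\Tr_{L_2/L_1}P)_1\big)=\sum_\gamma t(P_{\bar\gamma^{-1}}).\]
If $L_2$ is a test field, all the $t(P_\sigma)$ are equal to $\epsilon(P)/l$, which gives the first case of \eqref{eq6}. If not, $K'$ is contained in $L_2$ but not in $L_1$, so $\bar\gamma$ takes each value in $G$ equally often. The sum is then a multiple of $\sum_\sigma t(P_\sigma)=0$.

We check (R2). Consider the morphism $f=(f_1,\dots,f_r):C\to A^r$. For $J=(j_1,\dots,j_r)\in(\Z/l)^r$, the function
\[e_J(P_1,\dots,P_r)=e_{j_1}(P_1)\cdots e_{j_r}(P_r)\]
is a sign on $A^r$, by Lemmas \ref{l3} and \ref{l4}. The image of the left hand side of (R2) is
\[\sum_Jj_1\cdots j_r\,\deg_{e_J}(f_*\Div\phi),\]
and this vanishes by Proposition \ref{p1}.
\end{proof}

\subsection{The case of a local field}

\begin{prop}\label{p3} Suppose that $K$ is a local field with finite residue field of characteristic $\ne l$, and that $r\ge3$. Then $\theta$ induces an isomorphism $K_r(K;A)/l\simeq\Z/l$, and $s_l$ vanishes on this group.
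\end{prop}

\begin{proof} The map $s_l$ is $0$ because $K$ has cohomological dimension $2$. It remains to show that $\{a,\dots,a\}$ generates $K_r(K;A)/l$.

Consider first a symbol over a field $L$ containing $K'$. Since $A_L\simeq E_L^{l-1}$, we may assume that its $i$-th entry comes from some $u_i\in L^*$, through a homomorphism $E_L\to A_L$. By (R1), the symbol is divisible by $l$ if some $u_i$ is a norm from an extension in which some other $u_j$ is an $l$-th power. Let $\varpi$ be a uniformiser of $L$. This remark applies in two cases:
\begin{itemize}
\item $u_i$ and $u_j$ are units, using the unramified extension of degree $l$;
\item $u_i=(-1)^{l-1}\varpi$ and $u_j=\varpi$, using $L(\varpi^{1/l})$.
\end{itemize}
By additivity, we may assume that each $u_i$ is a unit or is equal to $\varpi$. The second case reduces us to symbols with at most one entry $\varpi$. As $r\ge3$, the first case shows that these are divisible by $l$.

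Now let $L$ be a finite extension of $K$ which is a test field, and let $P\in A(L)$ with $\epsilon(P)=0$. Represent $P$ by a unit $u\in L'$. Its norm to $L$ is a unit lying in $q^\Z$, so it equals $1$. By Hilbert's Theorem 90, $u=w/\sigma w$, where $\sigma$ generates $G$. Define $Q\in A(L')$ in the coordinates \eqref{eq3} by $Q_1=w$ and $Q_{\sigma^{-1}}=w^{-1}$, the other coordinates being trivial. Then $P=\Tr_{L'/L}Q$ by \eqref{eq4}.

By (R1) and the first part, any symbol over $L$ with an entry in $\Ker\epsilon$ is divisible by $l$. So, modulo $l$, every symbol over $L$ is a multiple of $\{a,\dots,a\}_{L/K}=[L:K]\{a,\dots,a\}$.
\end{proof}

\begin{ex} Let $A$ be an elliptic curve over a local field of odd residue characteristic. Suppose that it has nonsplit multiplicative reduction, and that its $j$-invariant has even valuation. Then $A$ is the twist of a Tate curve by the unramified quadratic extension $K'$, and $q$ is the norm of some $u\in K'$. This $u$ defines a point $a\in A(K)$ with $\epsilon(a)=1$. Hence $\Ker s_2=K_r(K;A)/2\simeq\Z/2$ for all $r\ge3$.
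\end{ex}

\section{Vanishing of a cup product}

To reach $r=2$, and fields of larger cohomological dimension, we need to kill the Galois symbol directly. We return to the notation of \S\ref{s3.1}. Let $\chi$ be a generator of $\Hom(G,\Q/\Z)\subset H^1(k,\Q/\Z)$, and let $n$ be invertible in $k$.

\begin{lemma}\label{l5} Let $b\in E(k)$ be killed by $nl$, and put $a=nb\in E(k)[l]\subset A(k)$.\\
a) The point $a$ is divisible by $n$ in $A(k')$.\\
b) If $\chi$ is divisible by $n$ in $H^1(k,\Q/\Z)$, then $\delta(a)\cup\delta(a)=0$ in $H^2(k,A[n]\otimes A[n])$.
\end{lemma}

\begin{proof} a) In \eqref{eq3}, all the coordinates of $a$ are equal to $nb$. Define $a'$ by $a'_1=(1-l)b$ and $a'_\sigma=b$ for $\sigma\ne1$. The coordinates of $a'$ add up to $0$, so $a'\in A(k')$. Since $nlb=0$, we have $na'=a$.

b) Put $M=A(k')[n]$. The class $\delta(a)$ is represented by the cocycle $\gamma\mapsto\gamma a'-a'$, so it comes from $H^1(G,M)$. Hence $\delta(a)\cup\delta(a)$ comes from $H^2(G,M\otimes M)$.

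As $G$ is cyclic, every element of the latter group has the form $m\cup\partial\chi$, where $m\in(M\otimes M)^G$ and $\partial\chi\in H^2(G,\Z)$ is the boundary of $\chi$ \cite[Ch.~VIII, \S4]{cl}. By hypothesis, the image of $\partial\chi$ in $H^2(k,\Z)$ is divisible by $n$. Since $nm=0$, the cup product vanishes over $k$.
\end{proof}

\section{The kernel of the Galois symbol}

We collect the hypotheses used so far.

\begin{ass}\label{a1} The field $k$ has a nontrivial nonarchimedean absolute value, with completion $K$. The integer $n$ is invertible in $k$, the prime $l$ divides $n$, and $\mu_l\subset k$. We are given:
\begin{itemize}
\item[(i)] an element $c\in k^*$ which is not an $l$-th power in $K$, such that the character $\chi$ of $k'=k(c^{1/l})$ is divisible by $n$ in $H^1(k,\Q/\Z)$;
\item[(ii)] an elliptic curve $E$ over $k$, with an isomorphism of $E_K$ onto a Tate curve;
\item[(iii)] a point $b\in E(k)$, killed by $nl$, such that $t(b)=1/nl$.
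\end{itemize}
We let $A$ be the abelian variety of \S\ref{s3.1}, and put $a=nb\in A(k)$ and $z=[a]-[0]\in CH_0(A)$.
\end{ass}

\begin{thm}\label{t1} Under Assumption \ref{a1}:\\
a) For every $r\ge2$, the symbol $\{a,\dots,a\}$ is a nonzero element of the kernel of
\[s_n:K_r(k;A)/n\to H^r(k,A[n]^{\otimes r}).\]
b) For every $r\ge1$, the exterior power $z^{\times r}$ is not divisible by $l$ in $CH_0(A^r)$.
\end{thm}

\begin{proof} We have $t(a)=1/l$, that is, $\epsilon(a)=1$.

a) By Proposition \ref{p2}, the composition
\[K_r(k;A)\to K_r(K;A_K)\xrightarrow{\ \theta\ }\Z/l\]
sends $\{a,\dots,a\}$ to $1$. As $l$ divides $n$, this symbol is not divisible by $n$. Its image under $s_n$ is the $r$-th cup power of $\delta(a)$, which is $0$ by Lemma \ref{l5} b).

b) Extend scalars to $K$ and apply Proposition \ref{p1} to the sign $e_J$ with $J=(1,\dots,1)$. Among the points occurring in $z^{\times r}$, only $(a,\dots,a)$ has sign $1$. Thus $\deg_{e_J}(z^{\times r})=1$.
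\end{proof}

\begin{cor}\label{c1} Let $k$ be a field, $n\ge2$ an integer invertible in $k$, and $l$ a prime factor of $n$. Suppose that $k$ has a nontrivial nonarchimedean absolute value whose completion has finite separable extensions of degrees divisible by arbitrarily large powers of $l$. Then there is an abelian variety $B$ over $k$ such that $s_n$ is not injective on $K_r(k;B)/n$ for any $r\ge2$.

The hypothesis holds for every field with a discrete valuation. In particular, it holds for global fields, nonarchimedean local fields and infinite finitely generated fields.
\end{cor}

\begin{proof} By Lemma \ref{l1} and Theorem \ref{t1}, it suffices to achieve Assumption \ref{a1} after a finite separable extension of $k$. Such extensions preserve the hypothesis. By Krasner's lemma, every finite separable extension of $K$ is the completion of one of them.

Choose an elliptic curve $E$ over $k$ with $|j(E)|>1$. It becomes a Tate curve over a separable extension of $K$ of degree at most $2$ \cite{tate}. After enlarging $k$, we may thus assume that (ii) holds, and that all points of $E[nl]$ are rational. Then $\mu_{nl}\subset k$ by the Weil pairing, and the class $b$ of $q^{1/nl}$ satisfies (iii).

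By hypothesis, $K$ has a finite Galois extension whose group contains an element of order $l$. Passing to the fixed field of this element, we may assume that $K$ has a cyclic extension of degree $l$. Then $K^{*l}\ne K^*$ by Kummer theory. Since $K^{*l}$ is open in $K^*$, there is $c\in k^*$ which is not an $l$-th power in $K$. Since $\mu_{nl}\subset k$, the Kummer character of $c^{1/nl}$ is defined, and its $n$-th multiple is that of $c^{1/l}$. This gives (i).

For the last assertion, adjoin roots of $l$-power order of a uniformiser.
\end{proof}

\begin{cor}\label{c2} Let $k$ be $\Q$ or $\Q_3$, let $A$ be the elliptic curve $y^2=x(x+2)(x+18)$ over $k$, and put $a=(0,0)$ and $z=[a]-[0]$.\\
a) For every $r\ge2$, the symbol $\{a,\dots,a\}$ is a nonzero element of the kernel of $s_2$ on $K_r(k;A)/2$.\\
b) The cycle $z\times z$ is a nonzero element of the kernel of
\[\cl:CH_0(A\times A)/2\to H^4_\et(A\times A,\Z/2).\]
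c) For every $r\ge3$, the cycle $z^{\times r}\in CH_0(A^r)$ has order $2$, is not divisible by $2$, and has trivial class in the continuous cohomology group $H^{2r}_\cont(A^r,\Z_2(r))$ of \cite{jannsen}. For $k=\Q_3$, it is orthogonal to $\Br(A^r)$.
\end{cor}

\begin{proof} a) Take the $3$-adic absolute value, and $n=l=c=2$. The number $2$ is not a square in $\Q_3$. The field $\Q(\sqrt2)$ lies in the cyclic quartic field $\Q(\zeta_{16}+\zeta_{16}^{-1})$. So (i) holds.

Let $E$ be the curve $y^2=x(x+1)(x+9)$. Its reduction modulo $3$ is the split nodal cubic $y^2=x^2(x+1)$, so (ii) holds. The point $b=(3,12)$ satisfies $2b=(0,0)$. The latter point has order $2$ and reduces to the node, so $t(2b)=1/2$. Replacing $b$ by $-b$ if necessary, we get (iii). The twist of $E$ by $\sqrt2$ is $A$, and $2b$ corresponds to $a$. Now apply Theorem \ref{t1} a).

b) By Lemma \ref{l5} a), $z$ becomes divisible by $2$ over $k'=k(\sqrt2)$. Hence $\cl(z)$ dies in $H^2_\et(A_{k'},\Z/2)$. The exact sequence of the double covering $A_{k'}\to A$ gives $\cl(z)=\chi\cup\eta$ for some $\eta\in H^1_\et(A,\Z/2)$. We have $\chi\cup\chi=(2,-1)=0$, since $2$ is a sum of two squares. Therefore $\cl(z\times z)=0$. The cycle is nonzero modulo $2$ by Theorem \ref{t1} b).

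c) We have $2z=0$, so the first two assertions follow from Theorem \ref{t1} b). For the same reason, the continuous class of $z$ is the Bockstein $\beta(\eta')$ of some $\eta'\in H^1_\et(A,\Z/2)$. Up to sign, the continuous class of $z^{\times r}$ is then
\[\beta\big(\eta'\times\cl(z^{\times(r-1)})\big),\]
which is $0$ by b). Finally, the pairing of a zero-cycle with $\Br(A^r)[m]$ only depends on its class in $H^{2r}_\et(A^r,\mu_m^{\otimes r})$. For $z^{\times r}$, this class vanishes for all $m$.
\end{proof}

Signs are not confined to abelian varieties.

\begin{thm}\label{t2} For every prime $p$, there is a smooth quartic surface $X$ over $\Q_p$ with the following property. For every $j\ge1$, there is a finite extension $L/\Q_p$ such that the cycle class map
\[CH_0(X_L)/2^j\to H^4_\et(X_L,\mu_{2^j}^{\otimes2})\]
is not injective.
\end{thm}

\begin{proof} Choose $c\in\Z_p^*$ such that $\Q_p(\sqrt c)$ is the unramified quadratic extension. Let $X\subset\P^3$ be given by
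\[(x_0x_1)^2-c\,(x_2^2-c\,x_3^2)^2+p^8H=0,\]
where $H$ is a quartic form over $\Z_p$ vanishing at $P_0=(1:0:0:0)$ and $P_1=(0:1:0:0)$. These equations are Zariski dense among those of the quartics through $P_0$ and $P_1$. We may therefore choose $H$ so that $X$ is smooth.

Let $K/\Q_p$ be finite and totally ramified. Then $c$ is not a square in $K$, and \S\ref{s2} applies with $l=2$. Consider a point of $X$ in a test field, normalised by $\max|x_i|=1$. By Lemma \ref{l2},
\[\max(|x_0x_1|,\,|x_2^2-cx_3^2|)\le|p|^4/|2|\le|p|^3.\]
A second application gives $\max(|x_2|,|x_3|)^2\le|p|^3/|4|<1$. Hence one of $|x_0|,|x_1|$ equals $1$, and the other is at most $|p|^3$.

It follows that the characteristic function $e$ of the condition $|x_1|<|x_0|$ is a sign on $X_K$. Indeed, we may take $g=x_1/x_0$ in Definition \ref{d1}, unless $x_0$ and $x_1$ both vanish on $C$, in which case $C$ has no points in test fields. The cycle $w=[P_0]-[P_1]$ has $\deg_e(w)=1$. By Proposition \ref{p1}, it is not divisible by $2$ in $CH_0(X_K)$.

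Let $K_\infty$ be the union of a tower of fields $\Q_p(p^{1/2^i})$. Its cohomological $2$-dimension is at most $1$ \cite[Ch.~II, \S3.3]{cg}. The geometric $H^3$ of a K3 surface with finite coefficients is $0$. So the Hochschild--Serre spectral sequence shows that $H^4_\et(X_{K_\infty},\mu_{2^j}^{\otimes2})$ injects into the geometric $H^4$. As $w$ has degree $0$, its class vanishes over $K_\infty$, hence over some finite layer $L$ of the tower. This $L$ is totally ramified, so $w$ is nonzero in $CH_0(X_L)/2^j$.
\end{proof}

\begin{rks}\label{r1} a) Somekawa's groups of abelian varieties over $p$-adic fields were studied by Raskind and Spie\ss\ \cite{rs}, who related them to zero-cycles on products of curves. Yamazaki \cite{yam} proved the injectivity of the Galois symbol for abelian varieties with split multiplicative reduction. The varieties of \S\ref{s3.2} acquire such reduction over $K'$, so the splitting hypothesis in his theorem cannot be dropped. For positive results on elliptic curves with good reduction, see for example Gazaki and Leal \cite{gl}.

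b) Corollary \ref{c1} needs some hypothesis on $k$. Over a finite field, the groups $K_r(k;A)$ vanish for $r\ge2$, by a theorem of Kahn \cite{kahn}.

c) Proposition \ref{p1} is modelled on the description of zero-cycles on real varieties by Colliot-Th\'el\`ene and Ischebeck \cite{cti}. Test fields play the role of real closed fields, and Lemma \ref{l2} replaces the positivity of a sum of two squares.

d) The first surface over a $p$-adic field with a noninjective cycle class map on zero-cycles is due to Parimala and Suresh \cite{ps}. It is a conic bundle over a hyperelliptic curve. Esnault and Wittenberg \cite{ew} proved injectivity with $l$-adic coefficients, for $l\ne p$, on a large class of surfaces. Theorem \ref{t2} concerns finite coefficients only, and its field $L$ depends on $j$.

e) Torsion cycles with trivial continuous class were constructed by Scavia and Suzuki \cite{ss}, and by Alexandrou and Schreieder \cite{as}. Multiplying by a torsion divisor class, as in Corollary \ref{c2} c), is a device found in Schoen \cite{schoen} and Schreieder \cite{schr}.

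f) Voevodsky \cite{voe} and Voisin \cite{voi} proved that an algebraically trivial cycle has a vanishing exterior power with rational coefficients. Theorem \ref{t1} b) shows that this fails with integral coefficients, even over $\Q_3$.
\end{rks}

\begin{qn} Let $E_1,\dots,E_r$ be elliptic curves over a number field. Is the Galois symbol \eqref{eq0} injective whenever $n$ is prime to $6$?
\end{qn}

\end{document}
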